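\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\fS}{\mathfrak S}
\newcommand{\bp}{\mathbf p}
\newcommand{\one}{\mathbf 1}
\newcommand{\lam}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\ord}{ord}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Star-shaped targets]{The Duffin--Schaeffer and Catlin conjectures for arbitrary star-shaped targets}
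\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K_1,K_2,\ldots$ be star-shaped subsets of the unit cube in $\R^d$. We give a necessary and sufficient condition for almost every $x$ to satisfy $qx\in K_q \pmod 1$ infinitely often, assuming no convexity, monotonicity or boundary regularity. In particular, the divergence of $\sum \varphi(q)\operatorname{vol}(K_q)/q$ is sufficient in every dimension. Duffin--Schaeffer-type counterexamples occur only when the targets concentrate along rational hyperplanes.
\end{abstract}

\maketitle

\section{Introduction}

By a \emph{target} we mean a Borel set $K\subseteq[-1/2,1/2]^d$ that is star-shaped about the origin, so that $sK\subseteq K$ for $0<s\le1$. If $K$ is the set of acceptable errors in an approximation problem, this says only that an acceptable error remains acceptable when it is scaled down. Given a sequence $\cK=(K_q)_{q\in\N}$ of targets, put
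\[
A_q=\{x\in\T^d: qx\in K_q+\Z^d\},\qquad W(\cK)=\limsup_{q\to\infty}A_q.
\]
The basic problem of homogeneous metric approximation is to find the Lebesgue measure $\lam(W(\cK))$. It is zero if $\sum\lam(K_q)$ converges, and one hopes that
\begin{equation}\label{Kh}
\sum_{q=1}^\infty\lam(K_q)=\infty\quad\Longrightarrow\quad\lam(W(\cK))=1.
\end{equation}

For decreasing cubes, this is Khintchine's theorem. Gallagher \cite{G62} extended it to decreasing targets that are closed under shrinking each coordinate separately, and Dodson and Kristensen \cite{DK} treated a class of planar star bodies, again under monotonicity. Without monotonicity, \eqref{Kh} holds for cubes when $d\ge2$ \cite{G65}, but fails when $d=1$ \cite{DS}. Chow, Hauke, Pollington and Ram\'irez \cite{CHPR} showed that it fails beneath every monotonic rate of decay with divergent sum. The substitutes for \eqref{Kh} on the line, conjectured by Duffin and Schaeffer \cite{DS} and by Catlin \cite{Cat}, were proved by Koukoulopoulos and Maynard \cite{KM}. We shall use their result in the following form, which is contained in \cite[Theorem 2]{KMY}.

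\begin{thm}[Koukoulopoulos, Maynard and Yang]\label{KMY}
Let $\psi:\N\to[0,1/2]$ be finitely supported, and let $N_\psi(t)$ count the reduced fractions $c/k$ with $|t-c/k|<\psi(k)/k$. Then, with an absolute implied constant,
\[
\int_0^1N_\psi(t)^2\dd t\ll\Psi+\Psi^2,\qquad\text{where }\Psi=\int_0^1N_\psi(t)\dd t.
\]
\end{thm}

Beresnevich, Haynes and Velani \cite[\S1.1]{BHV} observed that the known results required either convexity or monotonicity. Both assumptions have since been dispensed with for the hyperbolic targets of multiplicative approximation, by Fr\"uhwirth and Hauke \cite{FH} for reduced fractions and by Hauke-Treuer and Ram\'irez \cite{HR} for \eqref{Kh}. Those proofs use the particular geometry of the hyperbola. Here we determine $\lam(W(\cK))$ for every sequence of targets.

\subsection{Main results}

Let $d\ge2$. Our first result is that the Duffin--Schaeffer condition suffices whatever the shapes of the targets, and however they vary with $q$.

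\begin{thm}\label{thmA}
If $\cK$ is any sequence of targets such that
\[
\sum_{q=1}^\infty\frac{\varphi(q)}q\lam(K_q)=\infty,
\]
then $\lam(W(\cK))=1$.
\end{thm}

This follows from an exact criterion. Let $\cP$ contain one vector from each pair $\pm n$ of primitive vectors in $\Z^d$. For a Borel set $B\subseteq\R^d$ and $n\in\cP$, let
\[
w_{B,n}(t)=|n|^{-1}\operatorname{vol}_{d-1}\{y\in B:n\cdot y=t\}
\]
be the density of $n\cdot y$ on $B$. If $B$ lies in the unit cube then $w_{B,n}\le1$ almost everywhere, since $x\mapsto n\cdot x$ is a measure-preserving map from $\T^d$ to $\T$. Define
\begin{equation}\label{series}
\fS(\cK)=\inf\sum_{n\in\cP}\sum_{k=1}^\infty\varphi(k)\int_\R\min\Big\{1,\sum_{q:\,k\mid q}w_{K_{q,n},n}(qt)\Big\}\dd t,
\end{equation}
the infimum being over all Borel partitions $K_q=\bigsqcup_{n\in\cP}K_{q,n}$ of the targets.

\begin{thm}\label{thmB}
For every sequence $\cK$ of targets,
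\[
\lam(W(\cK))=\begin{cases}0,&\text{if }\fS(\cK)<\infty\\ 1,&\text{if }\fS(\cK)=\infty.\end{cases}
\]
\end{thm}

For $d=1$ and $K_q=(-\psi(q),\psi(q))$, the expression \eqref{series} is Catlin's series $2\sum_k\varphi(k)\sup_{k\mid q}\psi(q)/q$. In general, the term indexed by $(n,k)$ bounds the measure of the points approximated by rationals on the hyperplanes $n\cdot x=c/k$, where $(c,k)=1$. Thus, repeated covering of the neighbourhoods of rational hyperplanes is the only obstruction to \eqref{Kh}. Even the zero--one law in Theorem~\ref{thmB} appears to be new in this generality.

\begin{rem}
The infimum in \eqref{series} can be avoided. Our proof partitions each $K_q$ by a greedy procedure that looks at $K_q$ alone, and the series for this one partition converges if and only if $\fS(\cK)<\infty$.

The weight in Theorem \ref{thmA} cannot be omitted, as one sees by taking the product of a one-dimensional counterexample with a cube; compare \cite[Theorem~2]{HR}. Nor can the targets be arbitrary Borel sets. Indeed, one could then make $A_q$ equal to a single set of measure $2^{-j}$ for $2^j$ successive powers of two, for each $j$ in turn.
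\end{rem}

\subsection{Removing the weight}

Hauke-Treuer and Ram\'irez \cite{HR} raise the problem of which geometric properties allow monotonicity to be dropped from \eqref{Kh}, and suggest comparing diameters with volumes. It turns out that only sections by rational hyperplanes need to be controlled.

\begin{thm}\label{thmC}
Let $\cK$ be a sequence of targets, and let $\vartheta>0$. Suppose that there are Borel sets $B_q\subseteq K_q$ such that
\[
\sum_{q=1}^\infty\lam(B_q)=\infty,\qquad w_{B_q,n}(t)\ll\lam(B_q)^\vartheta
\]
uniformly in $q$, $n$ and $t$. Then $\lam(W(\cK))=1$.
\end{thm}

The hypothesis holds if the diameter of $B_q$ is $O(\lam(B_q)^\vartheta)$. This recovers \eqref{Kh} for cubes and, on truncating the hyperbolic region $|y_1\cdots y_d|<\psi$ to $\max|y_i|<\psi^{1/(d+1)}$, the main theorem of \cite{HR}. It also holds for arbitrarily thin rectangles in the plane whose long side has a fixed irrational, non-Liouville slope. Indeed, if the width is $b$ then $w_{B,n}\ll\min\{|n|^{-1},b|n|^{O(1)}\}$.

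Our results are homogeneous, and impose no coprimality conditions on the solutions. We do not address the inhomogeneous questions in \cite{CHPR}.

\subsection{Methods}

A target may be arbitrarily rough in the angular directions, so overlaps cannot be estimated by counting lattice points in it. However, its indicator function dominates an average of its own dilates. The Fourier transform of this average varies slowly along rays, which prevents it from concentrating on a sparse lattice, except along rational lines of small height (Lemma \ref{energy}). This handles the pairs $q,r$ for which $q/r$ has large height.

For the other pairs, we cut each target into pieces. Each piece comes with a rational subspace $V$, and is thin in all rational directions of small height outside $V$. We then retain those points $a/q$ that are reduced modulo $V$. If $V$ has codimension at least two, then a positive proportion survive. If $V$ is a hyperplane, then we weight the points as \eqref{series} suggests. Overlaps between distinct hyperplanes are controlled by Theorem~\ref{KMY}, and those within one hyperplane by running the argument again in dimension $d-1$.

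Joint coprimality was used in this way for $V=\{0\}$ by Gallagher \cite{G65}. The idea of setting a geometric power saving against a GCD sum appears in \cite{HR}, and a reduction to the Koukoulopoulos--Maynard estimates via step functions appears in \cite{FH}. Our zero--one argument is modelled on that of Cassels \cite{Cas}.

\subsection*{Notation}

We write $\T=\R/\Z$ and $e(t)=e^{2\pi it}$, and $|\cdot|$ is the Euclidean norm. The letter $p$ denotes a prime, $\mu$ is the M\"obius function, and $\ord$ is the order of a torsion point. The \emph{height} of $\eta\in\Q^d\setminus\{0\}$ is $|n|$, where $n\in\cP\cap\R\eta$. For a lattice $\Gamma\supseteq\Z^d$, we write $[\Gamma]=[\Gamma:\Z^d]$. The mean of a periodic function $\sigma$ on $\Z^d$ is $\E\sigma$, and $\hat\sigma(\zeta)=\E_a\sigma(a)e(-a\cdot\zeta)$. For a rational subspace $V\subsetneq\R^d$, let $\chi_{q,V}$ be the indicator function of the set of $a\in\Z^d$ such that
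\[
a\notin p\Z^d+(V\cap\Z^d)\qquad\text{for all }p\mid q.
\]
Its mean is $\prod_{p\mid q}(1-p^{-\operatorname{codim}V})$.

\section{Reduction to pieces}

\subsection{Proof of Theorems \ref{thmA} and \ref{thmB}}

Both theorems are consequences of the following uniform estimate, whose proof occupies most of the paper.

\begin{prop}\label{union}
For every sequence $\cK$ of targets,
\[
\lam\Big(\bigcup_qA_q\Big)\gg_d\min\{1,\fS(\cK)\}.
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{thmB}, assuming Proposition \ref{union}]
Suppose that $\fS(\cK)<\infty$, and fix partitions for which the series converges. Let $E_{n,k}$ be the set of $x\in\T^d$ such that $qx-a\in K_{q,n}$ for some $q$ and $a$ for which $n\cdot a/q$ has reduced denominator $k$. Given a reduced fraction $c/k$ and a multiple $q$ of $k$, the points $a$ with $n\cdot a/q=c/k$ account for a proportion $w_{K_{q,n},n}(qt)$ of the fibre $n\cdot x=c/k+t$. Hence $\lam(E_{n,k})$ is at most the corresponding term of the series, and almost every $x$ lies in only finitely many $E_{n,k}$. If such an $x$ lies in $W(\cK)$, then a single pair $(n,k)$ arises from infinitely many $q$. This forces $kn\cdot x\in\Z$, so $\lam(W(\cK))=0$.

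Now suppose that $\fS(\cK)=\infty$. Since $\sum_{k\mid q}\varphi(k)=q$, we have the following principle.
\begin{equation}\label{delete}
\text{Deleting a set $B$ from $K_{q,n}$ lowers the series by at most $\lam(B)$.}
\end{equation}
Every tail of $\cK$ therefore has $\fS=\infty$, and Proposition \ref{union} gives $\lam(W(\cK))\gg_d1$. As $w_{B/2,n}(t)=2^{1-d}w_{B,n}(2t)$, the same applies to the sequence $2^{-j}\cK$, for every $j$. The sets $W_j=W(2^{-j}\cK)$ decrease, so their intersection has positive measure. Moreover $2W_{j+1}\subseteq W_j$, so the intersection is mapped into itself by the ergodic transformation $x\mapsto2x$. It thus has full measure.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Keeping only the term $q=k$ in the inner sum of \eqref{series}, and recalling that $w\le1$, we obtain $\fS(\cK)\ge\sum_k\varphi(k)\lam(K_k)/k$.
\end{proof}

\subsection{Construction of the pieces}\label{sec:pieces}

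Here and in \S\ref{sec:overlap}, we fix $d\ge1$, $l\in\{0,1\}$ and $R\ge1$. We work with points $\bp=(z,y)\in\R^l\times\R^d$, identifying $\xi\in\R^d$ with $(0,\xi)$. Let $\Omega$ be the region $|y|\le R$, with the further condition $1\le|z|\le4$ if $l=1$. The variable $z$ is needed only in \S\ref{sec:shells}, where it measures the distance from a hyperplane. For a function $h(z,y)$, the Fourier transform $\hat h(z,\eta)$ and the density $w_{h,n}(z,t)$ of $n\cdot y$ are taken with $z$ fixed.

For a Borel set $B\subseteq\Omega$, define
\[
\cA h(\bp)=\int_1^2h(s\bp)\frac{\dd s}s,\qquad f_B=\cA^2\one_B,\qquad f_B^+(\bp)=\int_1^8\one_B(s\bp)\frac{\dd s}s.
\]
If $B$ lies in a target $K$, then $f_B$ vanishes outside $K$. The functions $\cA\one_B$, $f_B$ and $f_B^+$ have integral $\asymp\lam(B)$, and the first two are at most $1$. Furthermore,
\begin{equation}\label{radial}
\cA\one_B\le f_B^+,\qquad f_B(\bp)\le f_B^+(s\bp)\quad(\tfrac12\le s\le1),\qquad\sup_z\int f_B^+(z,y)\dd y\ll\lam(B).
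\end{equation}
For the last estimate when $l=1$, note that $|z|\asymp1$ on the support, so the integral over $s$ also averages over $z$.

Let $\rho\ge6$ and $0<\eps<1$. A \emph{$(\rho,\eps)$-piece} is a Borel set $B\subseteq\Omega$, together with a rational subspace $V\subsetneq\R^d$ and a \emph{level} $X\ge1$, such that
\begin{enumerate}
\item[(P1)] $X^{-\rho-\eps}\ll\lam(B)\ll X^{-\rho}$;
\item[(P2)] $\int_\R f_B^+(\bp+t\xi)\dd t\ll X^{-1}$ for all $\bp$ and all $\xi\in\Z^d\setminus V$ with $|\xi|\le X$;
\item[(P3)] if $V=n^\perp$ is a hyperplane, where $n\in\cP$, then $|n|\le X$.
\end{enumerate}
All implied constants may depend on $d,R,\rho,\eps$, but not on the piece. We call the piece \emph{flat} if $V$ is a hyperplane. A flat piece is a \emph{shell} if $l=0$ and
\begin{equation}\label{shell}
B\subseteq\{y:\psi\le|n\cdot y|<2\psi\}\quad\text{for some }\psi\in2^\Z\text{ with }\psi\le X^{1-\rho}/8.
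\end{equation}

\begin{lem}\label{decomp}
Let $\rho\ge6$ and $0<\eps<1$, and put $\rho_k=(10d^2/\eps)^{d-1-k}\rho$ for $0\le k<d$. Up to a null set, every Borel set $B\subseteq\Omega$ is a countable disjoint union of pieces, those with $\dim V=k$ being $(\rho_k,\eps)$-pieces, such that the following hold.
\begin{enumerate}
\item[(a)] For $Z\ge1$, there are $O(Z^\eps)$ pieces of level at most $Z$.
\item[(b)] At least half of the measure of $B$ is covered by pieces with $X^{-\rho_{\dim V}}\gg\lam(B)$.
\item[(c)] If $l=0$ and $d\ge2$, then the flat pieces are shells, with distinct pairs $(n,\psi)$.
\end{enumerate}
\end{lem}

\begin{proof}
If $\lam(B)$ exceeds a small constant, then $B$ is itself a piece, with $V=\{0\}$ and $X=1$. Otherwise, we remove pieces one at a time. Let $B_*$ be what remains at a given stage, and suppose that $\lam_*=\lam(B_*)>0$. For a tuple $\Xi=(\xi_1,\ldots,\xi_k)$ of linearly independent integer vectors, put
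\[
D_T(\bp;\Xi)=\int_{\R^k}\int_{1/T}^T\one_{B_*}\big(s(\bp+t_1\xi_1+\cdots+t_k\xi_k)\big)\frac{\dd s}s\dd t.
\]
Then
\begin{equation}\label{Dprops}
D_T(s\bp;\Xi)\ll D_{8T}(\bp;\Xi)\quad(\tfrac18\le s\le8),\qquad\int_\R D_T(\bp+t\xi;\Xi)\dd t=D_T(\bp;\Xi,\xi).
\end{equation}
Set $Y_0=1$ and $Y_k=\lam_*^{-1/\rho_{k-1}}$ for $1\le k\le d$. Say that $\Xi$ is \emph{rich} at $\bp$ if $k=0$, or if
\[
\max_i|\xi_i|\le Y_k,\qquad D_{64^k}(\bp;\Xi)\ge Y_k^{-2}.
\]
No $d$-tuple is rich, because $D_{64^d}\ll\lam_*$ in that case, as in \eqref{radial}. At each point of $B_*$, choose the first rich tuple of maximal length, in some fixed enumeration. By the pigeonhole principle, there is a $k$-tuple $\Xi$ that is chosen on a set $P$ of measure $\gg\lam_*Y_k^{-d^2}$. Let $V$ be its span, and let $X=Y_{k+1}$. Then $\lam_*=X^{-\rho_k}$ and $Y_k^{d^2}\le X^{\eps/10}$, which gives (P1) and (P3).

To verify (P2), put $T=64^k$. By \eqref{Dprops}, or trivially if $k=0$, we have $f_P^+\ll Y_k^2D_{8T}(\,\cdot\,;\Xi)$ everywhere. Moving $\bp$ along the line, we may suppose that $f_P^+(\bp)>0$, so that $s\bp\in P$ for some $s\in[1,8]$. The tuple $(\Xi,\xi)$ is not rich at $s\bp$, whence
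\[
\int_\R f_P^+(\bp+t\xi)\dd t\ll Y_k^2D_{8T}(\bp;\Xi,\xi)\ll Y_k^2D_{64T}(s\bp;\Xi,\xi)\le Y_k^2X^{-2}\le X^{-1}.
\]

If $l=0$, $d\ge2$ and $V=n^\perp$, then we modify $P$. For $y\in P$,
\[
Y_k^{-2}\le D_T(y;\Xi)\ll\int_{1/T}^Tw_{B_*,n}(s\,n\cdot y)\dd s\le\frac{\lam_*}{|n\cdot y|},
\]
so $|n\cdot y|\le X^{1-\rho}/8$, as $\lam_*$ is small. The set where $|n\cdot y|<\lam_*^2$ has measure $O(\lam_*^2)$. Hence some region of the form \eqref{shell} contains a proportion $\gg1/\log X$ of $P$. We replace $P$ by the whole intersection of $B_*$ with this region. Then (P1) still holds, and (P2) is clear from \eqref{shell}. The same region cannot be selected again, which gives (c).

Each step removes measure $\gg\lam_*X^{-\eps}$. So, for each $k$, there are $O(X^\eps)$ steps with $\dim V=k$ while $\lam_*$ remains in a dyadic range. Thus $\lam_*\to0$, and (a) follows. For (b), take the pieces removed while $\lam_*\ge\lam(B)/2$.
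\end{proof}

\section{Overlap estimates}\label{sec:overlap}

\subsection{The second moment of a system of pieces}

Let $\eps\le1/(100d)$. A \emph{system} is a finite family of $(\rho,\eps)$-pieces $(B_i,V_i,X_i)$ with denominators $q_i\in\N$, such that the pieces with any given denominator are disjoint and satisfy Lemma \ref{decomp}(a). We write $\lam_i=\lam(B_i)$ and $f_i=f_{B_i}$, and $V_i=n_i^\perp$ for flat pieces. Given weights $\sigma_i:(\Z/q_i\Z)^d\to[0,1]$, define functions on $\R^l\times\T^d$ by
\[
F_i(z,x)=\sum_{a\in\Z^d}\sigma_i(a)f_i(z,q_ix-a),\qquad F=\sum_iF_i.
\]
Norms and inner products are those of $L^2$. We use two kinds of weight.
\begin{itemize}
\item \emph{Reduced weights}: $\sigma_i=\chi_{q_i,V_i}$.
\item \emph{Catlin weights}: all of the pieces are shells, and $\sigma_i(a)=\theta_i(n_i\cdot a)\chi_{q_i,U_i}(a)$. Here $U_i\subsetneq V_i$ is a rational subspace, and $\theta_i:\Z/q_i\Z\to[0,1]$ satisfies
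\begin{equation}\label{mono}
\theta_i(mA)\le\theta_i(A)\qquad(m,A\in\Z).
\end{equation}
\end{itemize}
A reduced weight on a flat piece equals $\theta_i(n_i\cdot a)$, where $\theta_i(A)=\one_{(A,q_i)=1}$, and this also satisfies \eqref{mono}. For flat pieces, we put $\beta_i=\E\theta_i$ and
\[
G_i(z,x)=\sum_{A\in\Z}\theta_i(A)\,w_{f_i,n_i}(z,q_in_i\cdot x-A),\qquad G=\sum_iG_i.
\]
For other pieces, put $\beta_i=1$. Let $M=\sum_i\beta_i\lam_i$. Finally, let $S$ be the contribution to $\|F\|^2$ from pairs of terms $(i,a)$, $(j,b)$ whose centres lie on a common hyperplane, in the sense that
\[
n_i=n_j,\qquad n_i\cdot a/q_i=n_j\cdot b/q_j.
\]

\begin{prop}\label{moment}
\begin{enumerate}
\item[(i)] For reduced weights, $\|F\|^2\ll\sum_i\lam_i+(\sum_i\lam_i)^2$.
\item[(ii)] For Catlin weights, $\|F\|^2\ll M+M^2+\|G\|^2+S$.
\end{enumerate}
\end{prop}

\subsection{Two lemmas}

Write $\Phi_h(\eta)=\int|\hat h(z,\eta)|^2\dd z$, the integral being absent if $l=0$.

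\begin{lem}\label{energy}
Let $h\ge0$ be bounded, with compact support in $\{|y|\le R\}$, and let $f=\cA h$. Let $\Gamma\supseteq\Z^d$ be a lattice, let $m,H\ge1$, and let $n\in\cP$. Then
\begin{align}
\frac1{[\Gamma]}\sum_{\substack{\eta\in\Gamma\setminus\{0\}\\ \operatorname{height}(\eta)\ge H}}\Phi_f(m\eta)&\ll\frac{\|h\|^2}m\Big(\frac1H+\frac1m\Big),\label{high}\\
\frac1{[\Gamma]}\sum_{\eta\in\Gamma\cap\R n\setminus\{0\}}\Phi_f(m\eta)&\ll\frac{\|w_{h,n}\|^2}m.\label{line}
\end{align}
\end{lem}

\begin{proof}
Cauchy--Schwarz gives $\Phi_f(\eta)\ll\int_{1/2}^1\Phi_h(s\eta)\dd s$. We have $\Gamma\cap\R n=\Z n/k$ for some $k\le[\Gamma]$, and
\[
\sum_{j\ne0}\int_{1/2}^1\Phi_h(smjn/k)\dd s\ll\frac km\int_\R\Phi_h(tn)\dd t=\frac km\|w_{h,n}\|^2.
\]
This proves \eqref{line}.

The left-hand side of \eqref{high} is $O(\int\Phi_h\dd\nu)$, where $\nu=[\Gamma]^{-1}\sum_\eta\int_{1/2}^1\delta_{sm\eta}\dd s$, with $\eta$ in the same range. If $\phi$ is a Schwartz function equal to $1$ on $|y|\le R$, then $\hat h=\hat h*\hat\phi$, so $\Phi_h\ll\Phi_h*|\hat\phi|$. By Plancherel's theorem, it therefore suffices to show that
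\begin{equation}\label{ball}
\nu(\zeta+\mathbb B)\ll\frac1m\Big(\frac1H+\frac1m\Big)\qquad(\zeta\in\R^d),
\end{equation}
where $\mathbb B$ is the closed unit ball. Put $Z=1+|\zeta|$. Any $\eta$ that contributes to \eqref{ball} lies in the symmetric convex body
\[
\mathcal T=\frac2m\big([-\zeta,\zeta]+\mathbb B\big),
\]
and contributes $O(1/(Z[\Gamma]))$.

If $\Gamma\cap\mathcal T$ lies on a line $\R n$, then it has $O(Z[\Gamma]/(m|n|))$ non-zero points, and these are counted only if $|n|\ge H$. Otherwise, the successive minima $\tau_1,\ldots,\tau_d$ of $\mathcal T$ with respect to $\Gamma$ satisfy $\tau_1,\tau_2\le1$. The standard estimate $\#(\Gamma\cap t\mathcal T)\asymp_d\prod_k(1+t/\tau_k)$, see \cite[\S3.5]{TV}, then gives
\[
m^2\#(\Gamma\cap\mathcal T)\ll\#(\Gamma\cap m\mathcal T)\ll Z[\Gamma],
\]
since $m\mathcal T$ is covered by $O(Z)$ unit cubes. In both cases we obtain \eqref{ball}.
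\end{proof}

For $q,r\in\N$, we henceforth write
\[
g=(q,r),\qquad q=gu,\qquad r=gv.
\]
We require a standard type of bound for GCD sums, and include a proof by the method of Lewko and Radziwi\l\l\ \cite{LR}.

\begin{lem}\label{gcd}
If $a_q\ge0$ is finitely supported, $Y\ge2$ and $k\in\N$, then
\[
\sum_{q,r:\,uv\le Y}\frac{a_qa_r}{\sqrt{uv}}\ll_k(\log Y)^k\Big(\sum_qa_q\Big)^{2/k}\Big(\sum_qa_q^2\Big)^{1-1/k}.
\]
\end{lem}

\begin{proof}
Let $\mathbb X$ be a completely multiplicative function whose values at primes are independent and uniform on the unit circle. Put $P=\sum_qa_q\mathbb X(q)$ and $Q=\sum_{m\le Y}\mathbb X(m)/\sqrt m$. The sum is at most
\[
\E|PQ|^2\le(\E|P|^2)^{1-1/k}\big(\|P\|_\infty^2\,\E|Q|^{2k}\big)^{1/k}.
\]
Finally, $\E|Q|^{2k}\le\sum_{m\le Y^k}d_k(m)^2/m\ll_k(\log Y)^{k^2}$, where $d_k$ is the $k$-fold divisor function.
\end{proof}

\subsection{Proof of Proposition \ref{moment}}

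By the triangle inequality, we may suppose that all of the pieces are flat, or that none are. Pieces with a common denominator $q$ are disjoint, so $\sum_{q_i=q}F_i\ll1$. Pairs with $q_i=q_j$ therefore contribute $O(\int F)=O(M)$ to $\|F\|^2$.

Consider a pair with $q=q_i\ne r=q_j$. By symmetry, assume that $X:=X_i\ge X_j$, and put
\[
L=X^{1/(20d)}.
\]
For $\xi\in\Z^d$, the solutions to $ub-va=\xi$ have the form $(a_0+ut,b_0+vt)$, where $t\in\Z^d$. Let $N(\xi)$ be the mean of $\sigma_i(a)\sigma_j(b)$ over these. Unfolding the integral gives
\begin{equation}\label{unfold}
\langle F_i,F_j\rangle=\sum_{\xi\in\Z^d}N(\xi)C(\xi),\qquad C(\xi)=u^{-d}\iint f_i(z,y)f_j\Big(z,\frac{vy-\xi}u\Big)\dd y\dd z.
\end{equation}
The function $C$ is continuous, is supported in $|\xi|\le R(u+v)$, and satisfies
\[
C\ll\min\{\lam_i,\lam_j\},\qquad\hat C(\eta)=\int\hat f_i(z,v\eta)\overline{\hat f_j(z,u\eta)}\dd z.
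\]
Let $C^+$ be defined in the same way using $f_{B_i}^+$ and $f_{B_j}^+$. By \eqref{radial},
\begin{equation}\label{Cplus}
C(\xi)\ll\int_{1/2}^1C^+(s\xi)\dd s,\qquad\int C\le\int C^+\ll\lam_i\lam_j.
\end{equation}
For flat pieces, the terms of \eqref{unfold} with $\xi\in V_i=V_j$ are those counted by $S$. Observe also that
\begin{equation}\label{kill}
N(\xi)=0\qquad\text{for reduced weights and }\xi\in V_i\cap V_j.
\end{equation}
Indeed, $uv>1$. If $p\mid u$, then $va\equiv-\xi\pmod p$, so $\chi_{q,V_i}(a)=0$. The case $p\mid v$ is similar.

\subsubsection{Pairs with $u,v\le L$}

Only $\xi$ with $|\xi|\ll L$ contribute. The points $a_0+ut$ form a proportion $u^{-d}$ of $\Z^d$, so $N(\xi)\le u^d\beta_i$. Likewise $N(\xi)\le v^d\beta_j$, whence $N(\xi)\le L^d\sqrt{\beta_i\beta_j}$. We claim that every non-zero term of \eqref{unfold} that is not counted by $S$ has
\begin{equation}\label{near}
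C(\xi)\ll LX^{-1/2}\sqrt{\lam_i\lam_j}.
\end{equation}

If $\xi\notin V_j$, then $C(\xi)\ll L\lam_i/X_j$. This follows from \eqref{Cplus} and (P2) if $|\xi|\le X_j$, and otherwise it is trivial because $X_j\ll L$. By (P1), we have $\lam_i/\lam_j\ll X^\eps(X_j/X)^2$, and \eqref{near} follows. If $\xi\notin V_i$, then in the same way $C(\xi)\ll L\lam_j/X$, and we take the geometric mean with $C(\xi)\ll\lam_i$.

By \eqref{kill}, the only other case is that of two shells with $n_i\ne n_j$. The integrand in $C(\xi)$ is then supported on the intersection of two slabs. Since $|n_i\wedge n_j|\ge1$ and $\rho\ge6$, we infer from \eqref{shell} and (P1) that
\[
C(\xi)\ll(XX_j)^{1-\rho}\ll X^{-1}\sqrt{\lam_i\lam_j}.
\]
This proves the claim.

Among these pairs with $X\in[Z,2Z)$, each index has $O(L^2Z^\eps)$ partners. Apart from $S$, their total contribution is therefore
\[
\ll L^{2d+3}Z^{\eps-1/2}M\ll Z^{-1/5}M.
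\]
Summing over powers of two gives $O(M)$.

\subsubsection{Pairs with $\max\{u,v\}>L$}

Let $\cL=\R n_i$ if the pieces are flat, and $\cL=\{0\}$ otherwise. We first show that, for every lattice $\Gamma\supseteq\Z^d$,
\begin{equation}\label{far}
\frac1{[\Gamma]}\sum_{\eta\in\Gamma\setminus\cL}|\hat C(\eta)|\ll E:=\Big(\frac{\lam_i\lam_j}{Luv}\Big)^{1/2}.
\end{equation}
For the frequencies of height at least $L$, this follows from Cauchy--Schwarz and \eqref{high}, with $H=L$.

Next, let $n\in\cP\setminus\cL$ with $|n|<L$. The hyperplane $n^\perp$ is not contained in $V_i$, and it is spanned by integer vectors of length at most $|n|$, so one of these lies outside $V_i$. Integrating first in this direction and using (P2), we find that $h=\cA\one_{B_i}$ satisfies $w_{h,n}\ll1/X$. Hence $\|w_{h,n}\|^2\ll\lam_i/X$. We apply \eqref{line} to $f_i$, and \eqref{high} with $H=1$ to $f_j$. The line $\R n$ is then seen to contribute $O((\lam_i\lam_j/(Xuv))^{1/2})$. There are $O(L^d)$ such lines, and \eqref{far} follows.

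By \eqref{high}, the function $\hat C$ is absolutely summable over $\Gamma$, which justifies our uses of Poisson summation. If the pieces are not flat, then
\begin{equation}\label{case0}
\langle F_i,F_j\rangle\le\sum_{\xi\in\Z^d}C(\xi)=\sum_{\eta\in\Z^d}\hat C(\eta)\ll\lam_i\lam_j+E.
\end{equation}

Suppose now that the pieces are flat. Here $\beta_i$ and $\beta_j$ may be arbitrarily small in terms of $X$, so we must retain them in the error term. Let $\delta$ denote an arbitrarily small positive number, which may change from line to line, and on which implied constants may depend.

A periodic function $\theta\ge0$ satisfying \eqref{mono} is invariant under multiplication by units, so $\hat\theta(\alpha)$ depends only on $k=\ord\alpha$. The formula $c_k(A)=\sum_{h\mid(k,A)}\mu(k/h)h$ for Ramanujan's sum yields
\[
\varphi(k)\hat\theta(\alpha)=\E(\theta c_k)=\sum_{h\mid k}\mu(k/h)\,\E_A\theta(hA).
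\]
By \eqref{mono} and the divisor bound, we deduce that
\begin{equation}\label{thetahat}
\hat\theta(\alpha)\ll(\ord\alpha)^{\delta-1}\,\E\theta.
\end{equation}

\emph{Case 1: $n_i\ne n_j$.} We bound $\sigma_i(a)$ from above by $\sigma(a)=\theta_i(n_i\cdot a)$. The resulting majorant of $F_i$ has the same Fourier coefficients on $\Z n_i$ as $G_i$, and $G_i$ has no others. Thus, by Parseval's identity,
\[
\langle F_i,F_j\rangle\le\langle G_i,F_j\rangle+\sum_{\eta\in(guv)^{-1}\Z^d\setminus\cL}|\hat\sigma(v\eta)\hat\sigma_j(u\eta)\hat C(\eta)|.
\]
Both weights are invariant under units. Consequently, the coefficient of $|\hat C(\eta)|$ is constant on the generators of each finite cyclic subgroup of $\T^d$. Applying \eqref{far} to the preimage of each such subgroup, we see that the sum is $O(\Sigma E)$, where
\[
\Sigma=\sum_{\eta\in\Q^d/\Z^d}|\hat\sigma(v\eta)\hat\sigma_j(u\eta)|(\ord\eta)^\delta.
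\]

Let $\T_i$, $\T_j$ and $\T_U$ be the images in $\T^d$ of $\R n_i$, $\R n_j$ and $U_j^\perp$, and let $c=\dim\T_U\ge2$. The function $\hat\sigma$ is supported on $\T_i$, where it obeys \eqref{thetahat}. For Catlin weights, $\hat\sigma_j$ is supported on $\T_U$, and there M\"obius inversion and \eqref{thetahat} give
\begin{align*}
\hat\sigma_j(\zeta')&=\sum_{m\mid r}\frac{\mu(m)}{m^c}\,\E_a\theta_j(mn_j\cdot a)e(-a\cdot m\zeta')\\
&\ll\beta_j\sum_{m:\,m\zeta'\in\T_j}m^{-c}(\ord m\zeta')^{\delta-1}.
\end{align*}
For reduced weights, the same bound holds with only the term $m=1$.

Fix $m$. The points $\zeta=v\eta$ and $\zeta'=u\eta$ determine $\eta$, and $u\zeta=v\zeta'$. In particular, once $\zeta$ and $m\zeta'$ are known, there are at most $(m,v)^c$ possibilities for $\zeta'\in\T_U$. Moreover, the point $muv\eta=mu\zeta=vm\zeta'$ lies in the group $\T_i\cap\T_j$, whose order $\Delta$ is at most $|n_i||n_j|\le X^2$. Hence $\eta$, $\zeta$ and $m\zeta'$ are all annihilated by $J=muv\Delta$. The sum of $(\ord\alpha)^{\delta-1}$ over the points of a circle annihilated by $J$ is $O(J^\delta)$. Therefore
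\[
\Sigma\ll\beta_i\beta_j\sum_{m=1}^\infty\frac{(m,v)^2}{m^2}(muv\Delta)^\delta\ll\beta_i\beta_j(Xuv)^\delta,
\]
and so
\begin{equation}\label{case1}
\langle F_i,F_j\rangle\le\langle G_i,F_j\rangle+O\big(\beta_i\beta_j(Xuv)^\delta E\big).
\end{equation}

\emph{Case 2: $n_i=n_j=n$.} We have $N(\xi)\le N_1(n\cdot\xi)$, where $N_1(\kappa)$ is the mean of $\theta_i(A)\theta_j(A')$ over the solutions to $uA'-vA=\kappa$. With $C_1=w_{C,n}$, the one-dimensional form of \eqref{unfold} reads
\begin{equation}\label{GG}
\langle G_i,G_j\rangle=\sum_{\kappa\in\Z}N_1(\kappa)C_1(\kappa).
\end{equation}
Fourier expansion gives
\[
N_1(\kappa)=\sum_{\alpha\in\Q/\Z}\hat\theta_i(-v\alpha)\hat\theta_j(u\alpha)e(\kappa\alpha)=\sum_k\gamma_kc_k(\kappa)=\sum_{h\mid\kappa}\gamma'_h,
\]
where $\gamma_k\ll\beta_i\beta_j(k,uv)k^{\delta-2}$ by \eqref{thetahat}, and
\[
\gamma'_h=h\sum_m\mu(m)\gamma_{hm}\ll\beta_i\beta_j(uv)^\delta(h,uv)h^{\delta-1}.
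\]
By Poisson summation and \eqref{far} with $\Gamma=\Z^d+\Z n/h$, we have
\[
\sum_{\xi:\,h\mid n\cdot\xi}C(\xi)=\sum_{\kappa:\,h\mid\kappa}C_1(\kappa)+O(E)
\]
uniformly in $h$. Taking $h$ large isolates the terms with $n\cdot\xi=0$ and $\kappa=0$, so the estimate remains valid with these terms deleted. After the deletion, both sums vanish unless $h\le D:=R|n|(u+v)$. Since $\sum_{h\le D}|\gamma'_h|\ll\beta_i\beta_j(Xuv)^\delta$, we conclude that
\begin{equation}\label{case2}
\sum_{\xi\notin V_i}N(\xi)C(\xi)\le\langle G_i,G_j\rangle+O\big(\beta_i\beta_j(Xuv)^\delta E\big).
\end{equation}

\subsubsection{Completion of the proof of Proposition \ref{moment}}

We sum the errors $\beta_i\beta_j(Xuv)^\delta E$ from \eqref{case0}, \eqref{case1} and \eqref{case2}. If $uv>X^{8\rho}$, then the error is $O(\beta_i\lam_i\beta_j\lam_j)$ by (P1), so these pairs contribute $O(M^2)$. For the other pairs with $X\in[Z,2Z)$, put
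\[
a_q=\sum_{i:\,q_i=q,\ X_i<2Z}\beta_i\sqrt{\lam_i},\qquad\text{so that}\qquad\sum_qa_q\ll Z^\rho M,\quad\sum_qa_q^2\ll Z^\eps M.
\]
By Lemma \ref{gcd}, they contribute
\[
\ll Z^{\delta+2\rho/k+\eps-1/(40d)}M^{1+1/k}.
\]
The exponent of $Z$ is negative for large $k$ and small $\delta$, so the total error is $O(M+M^2)$.

This proves (i) when the pieces are not flat. For flat pieces, we have shown that
\[
\|F\|^2\ll M+M^2+\langle G,F\rangle+\|G\|^2+S.
\]
The term $\langle G,F\rangle\le\|G\|\|F\|$ can be absorbed, giving (ii).

For reduced weights, we have $S\ll M$ by \eqref{kill}, and it remains to estimate $\|G\|^2$. If $n_i\ne n_j$, then $G_i$ and $G_j$ share only the zero frequency, so $\langle G_i,G_j\rangle\ll\lam_i\lam_j$. If $n_i=n_j$ and $q_i\ne q_j$, then $N_1(0)=0$, so \eqref{GG} and \eqref{Cplus} yield
\[
\langle G_i,G_j\rangle\ll\sum_{\kappa\ne0}\int_{1/2}^1w_{C^+,n_i}(s\kappa)\dd s\ll\int C^+\ll\lam_i\lam_j.
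\]
Finally, the sum of the $G_i$ with a given pair $(n_i,q_i)$ is bounded, being an average of translates of the corresponding sum of the $F_i$. The remaining pairs thus contribute $O(M)$. This completes the proof of (i). \qed

\section{Completion of the proofs}

In this section, we prove Proposition \ref{union} and Theorem \ref{thmC}. Let $d\ge2$ and $\eps=1/(200d)$. If each piece $B_i$ of a system lies in $K_{q_i}$, then $F$ vanishes outside $\bigcup_qA_q$, and so
\begin{equation}\label{CS}
\lam\Big(\bigcup_qA_q\Big)\ge\frac{(\int F)^2}{\|F\|^2}.
\end{equation}

\subsection{Pieces that are not flat}

For such pieces, the reduced weights have mean at least $6/\pi^2$. By \eqref{CS} and Proposition \ref{moment}(i), every system of them satisfies
\begin{equation}\label{nonflat}
\lam\Big(\bigcup_qA_q\Big)\gg\min\Big\{1,\sum_i\lam_i\Big\}.
\end{equation}
The same follows for any countable family of non-flat pieces supplied by Lemma \ref{decomp}, on separating the values of $\dim V$ and passing to finite subfamilies.

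\begin{proof}[Proof of Theorem \ref{thmC}, assuming Theorem \ref{thmB}]
By the zero--one law, it suffices to show that $\lam(W(\cK))>0$. This is clear unless $\lam(B_q)\to0$, which we now assume. Apply Lemma \ref{decomp} to $B_q$, with $l=0$ and $\rho=6+4/\vartheta$. If one of the pieces in part (b) is flat, then (P1) and \eqref{shell} give
\[
\sup_tw_{B_q,n}(t)\gg X^{-2}\gg\lam(B_q)^{2/\rho}.
\]
For large $q$, this contradicts the hypothesis. The non-flat pieces therefore have infinite total measure, and we apply \eqref{nonflat} to the tails of $\cK$.
\end{proof}

\subsection{Proof of Proposition \ref{union}}\label{sec:shells}

Decompose each $K_q$ by Lemma \ref{decomp}, with $l=0$ and $\rho=6$. We assign each shell to the part $K_{q,n}$ given by its normal vector, and the rest of $K_q$ to an arbitrary part.

Let $B_i$ now run through the shells. Choose $s_i\in2^\Z$ with $s_i\le\psi_i/q_i<2s_i$, so that $s_i\le|n_i\cdot y|/q_i<4s_i$ on $B_i$. By Lemma \ref{decomp}(c), the triples $(q_i,n_i,s_i)$ are distinct. Put
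\[
w_i=\frac{\lam_i}{q_is_i},\qquad H(n,k,s)=\sum_{\substack{i:\,k\mid q_i\\ n_i=n,\ s_i=s}}w_i,
\]
and
\[
T_n=\sum_{k,s}\varphi(k)\,s\min\{1,H(n,k,s)\},\qquad T=\sum_nT_n.
\]
The function $t\mapsto w_{B_i,n_i}(q_it)$ is supported in $|t|\le4s_i$ and has integral $s_iw_i$. Thus, by \eqref{delete}, the series for our partition is at most $O(T)$ plus the total measure of the non-flat pieces. In view of \eqref{nonflat}, it suffices to prove that
\begin{equation}\label{goal}
\lam\Big(\bigcup_qA_q\Big)\gg\min\{1,T\}.
\end{equation}
By monotone convergence, we may assume that there are only finitely many shells.

\subsubsection{Construction of the weights}

For each $n$, choose a Minkowski-reduced basis $\omega_1,\ldots,\omega_{d-1}$ of $n^\perp\cap\Z^d$, as well as $\omega_0\in\Z^d$ with $n\cdot\omega_0=1$. For $y'\in\R^{d-1}$, write $\omega y'=\sum_{m\ge1}y'_m\omega_m$, and note that $|\omega y'|\gg|y'|$. With $n=n_i$, let $\tilde B_i\subseteq\R\times\R^{d-1}$ be the preimage of $B_i$ under the linear map
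\begin{equation}\label{chart}
(z,y')\mapsto q_is_iz\frac n{|n|^2}+\omega y'.
\end{equation}
The lattice $n^\perp\cap\Z^d$ has covolume $|n|$, so $\lam(\tilde B_i)=w_i$. On $\tilde B_i$, we have $1\le|z|\le4$ and $|y'|\ll1$.

We apply Lemma \ref{decomp} to $\tilde B_i$, in dimension $d-1$, with $l=1$ and $\rho=7$. Let $\tilde B_j$, for $j\in J_i$, be the pieces from part (b), and let $\tilde U_j\subsetneq\R^{d-1}$ be their subspaces. Since $w_i\ge\lam_i\gg X_i^{-7}$, their levels are $O(X_i)$. Consequently, $\#J_i\ll X_i^\eps$ and $\lam(\tilde B_j)\gg w_iX_i^{-\eps}$.

Let $B'_j\subseteq B_i$ be the image of $\tilde B_j$ under \eqref{chart}. We give it the subspace $V_i$, the level $X_i$ and the denominator $q_i$. These sets form a system of $(6,2\eps)$-shells, covering at least half of each $B_i$. For $j\in J_i$, we use the weight
\[
\sigma_j(a)=\theta_i(n_i\cdot a)\,\chi_{q_i,\omega\tilde U_j}(a),\qquad\theta_i(A)=\frac1{\max\{1,H(n_i,q_i/(A,q_i),s_i)\}}.
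\]
Replacing $k$ by a divisor cannot decrease $H(n,k,s)$, so \eqref{mono} holds, and these are Catlin weights. Let $F$, $G$, $M$ and $S$ refer to this system.

Exactly $\varphi(k)$ residues $A$ modulo $q_i$ have $q_i/(A,q_i)=k$, for each $k\mid q_i$. Hence
\[
\sum_i\lam_i\,\E\theta_i=\sum_i\sum_{k\mid q_i}\frac{\varphi(k)s_iw_i}{\max\{1,H(n_i,k,s_i)\}}=T.
\]
Since $\omega\tilde U_j$ has codimension at least two, \eqref{mono} gives
\[
\E\sigma_j\ge\E\theta_i-\sum_pp^{-2}\,\E_A\theta_i(pA)\ge\tfrac12\E\theta_i.
\]
Thus $M\le T$ and $\int F\gg T$. By \eqref{CS} and Proposition \ref{moment}(ii), the estimate \eqref{goal} will follow once we show that
\[
\|G\|^2\ll T+T^2,\qquad S\ll T.
\]

\subsubsection{The estimate for $G$}

Write $G(x)=\sum_nG^{(n)}(n\cdot x)$, grouping the shells by their normal vectors. We have $\sum_{j\in J_i}f_{B'_j}\le f_{B_i}$ and
\[
w_{f_{B_i},n_i}(t)\ll\int_1^4w_{B_i,n_i}(st)\dd s\le\frac{\lam_i}{|t|}.
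\]
So the function $t\mapsto w_{f_{B_i},n_i}(q_it)$, which is supported in $s_i/4\le|t|<4s_i$, is $O(w_i)$. Each $t$ lies in this range for $O(1)$ values of $s_i$. It follows that
\[
G^{(n)}(t)\ll\sum_k\sum_{(c,k)=1}g_k\Big(t-\frac ck\Big),\qquad g_k(t)=\min\Big\{1,\sum_{s>|t|/4}\min\{1,H(n,k,s)\}\Big\}.
\]
For $0<\alpha<1$, the set $\{g_k>\alpha\}$ is an interval $|t|<\psi_\alpha(k)/k$, and $\psi_\alpha(k)\le1/2$ by \eqref{shell}. In the notation of Theorem \ref{KMY}, we therefore have $G^{(n)}\ll\int_0^1N_{\psi_\alpha}\dd\alpha$. The means $\Psi_\alpha$ of the functions $N_{\psi_\alpha}$ satisfy
\[
\int_0^1\Psi_\alpha\dd\alpha=\sum_k\varphi(k)\int_\R g_k\ll T_n.
\]
Theorem \ref{KMY}, together with the inequalities of Minkowski and Cauchy--Schwarz, now gives
\[
\|G^{(n)}\|\ll\int_0^1(\Psi_\alpha^{1/2}+\Psi_\alpha)\dd\alpha\ll T_n^{1/2}+T_n.
\]
For distinct $n\in\cP$, the random variables $n\cdot x$ on $\T^d$ are pairwise independent, and $\int G^{(n)}\ll T_n$. Hence $\|G\|^2\ll T+T^2$.

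\subsubsection{The estimate for $S$}

For a reduced fraction $c/k$, let $F_{n,c/k}$ be the function on $\R^d$ formed by the terms of $F$ with $n_i=n$ and $n\cdot a/q_i=c/k$. Unfolding gives
\[
S=\sum_n\sum_{c/k\in\Q\cap[0,1)}\int_{\R^d/(n^\perp\cap\Z^d)}F_{n,c/k}(x)^2\dd x.
\]
Substitute
\[
x=\frac ck\omega_0+t\frac n{|n|^2}+\omega x',\qquad a=\frac{cq_i}k\omega_0+\omega a',
\]
where $(t,x')\in\R\times\T^{d-1}$ and $a'\in\Z^{d-1}$. The Jacobian is $1$, and $q_ix-a$ is the image of $(t/s_i,q_ix'-a')$ under \eqref{chart}. As $(cq_i/k,q_i)=q_i/k$, we also have
\[
\chi_{q_i,\omega\tilde U_j}(a)=\chi_{q_i/k,\tilde U_j}(a').
\]
Radial averaging commutes with linear maps. The terms of $F_{n,c/k}$ with $s_i=s$ therefore sum to
\[
\frac{\tilde F(t/s,kx')}{\max\{1,H\}},\qquad H=H(n,k,s),
\]
where
\[
\tilde F(z,x')=\sum_{\substack{i:\,k\mid q_i\\ n_i=n,\ s_i=s}}\ \sum_{j\in J_i}\ \sum_{a'\in\Z^{d-1}}\chi_{q_i/k,\tilde U_j}(a')\,f_{\tilde B_j}\Big(z,\frac{q_i}kx'-a'\Big).
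\]
The denominators $q_i/k$ are distinct for distinct $i$. After separating the values of $\dim\tilde U_j$, we see that $\tilde F$ comes from at most $d-1$ systems in dimension $d-1$, with $l=1$, reduced weights, and total measure at most $H$. Proposition \ref{moment}(i) gives $\|\tilde F\|^2\ll H+H^2$.

Only $O(1)$ values of $s$ contribute for each $t$, and $x'\mapsto kx'$ preserves measure. We conclude that
\[
S\ll\sum_{n,k,s}\varphi(k)\,s\,\frac{H+H^2}{\max\{1,H\}^2}\ll T.
\]
This establishes \eqref{goal}, completing the proof of Proposition \ref{union}, and with it the proofs of Theorems \ref{thmA}, \ref{thmB} and \ref{thmC}. \qed

\end{document}
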